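\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Failure of Borg's theorem for analytic quasiperiodic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct nonconstant analytic quasiperiodic potentials on the line, with three or more frequencies, whose spectrum is $[0,\infty)$. More generally, for a dense set of frequency vectors, every finite-gap set is the spectrum of such a potential, and the spectral type is purely singular continuous.
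\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a bounded real function and let
\[
H_V=-\frac{d^2}{dx^2}+V
\]
act in $L^2(\R)$. By a finite-gap set we mean a set of the form
\begin{equation}\label{eq:S}
\cS(a)=[a_1,a_2]\cup\dots\cup[a_{2g-1},a_{2g}]\cup[a_{2g+1},\infty),\qquad a_1<\dots<a_{2g+1},\quad g\ge0.
\end{equation}
Borg's theorem \cite{Borg} states that a periodic potential whose spectrum is a half-line is constant. More generally, a periodic potential with finite-gap spectrum is algebro-geometric; see \cite{DMN}. The same conclusions hold for reflectionless potentials \cite{CGHL,SY}. By Kotani theory \cite{Kotani}, they therefore hold for almost periodic potentials whose Lyapunov exponent vanishes on the spectrum. In that case the spectrum also determines the frequencies of $V$, through the positions of the slits of its Marchenko--Ostrovskii comb \cite{MO,SY}. A typical set with $g$ gaps then requires $g$ independent frequencies.

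This paper asks whether the hypothesis on the Lyapunov exponent can be dropped when $V$ is quasiperiodic. For small analytic potentials with a Diophantine frequency vector it can, since it is automatic by Eliasson's work \cite{Eliasson}. In this regime there are quantitative forms of Borg's theorem. The Fourier coefficients of $V$ are controlled by the gap lengths, by Damanik--Goldstein \cite{DG}, and by the slit heights, by Binder--Damanik--Goldstein--Luki\'c \cite{BDGL}. For analytic one-frequency operators on $\Z$, which correspond to two frequencies on $\R$, Cantor spectrum is known in great generality \cite{GS,GJY,HSY}. For a generic sampling function it occurs at all irrational frequencies and all nonzero couplings \cite{Gen}.

In the other direction, Chulaevsky--Sinai \cite{CS} predicted that additional frequencies can prevent gaps from forming. Goldstein--Schlag--Voda \cite{GSV} proved that the spectrum of a multi-frequency operator on $\Z$ is an interval for a class of large analytic potentials; see also Kr\"uger \cite{Kruger} for the skew-shift. These are results at large coupling. On the line, every bounded potential is a weak perturbation at high energy, and infinitely many gaps have to be excluded there. To our knowledge, it has remained open whether a nonconstant quasiperiodic potential on the line must open at least one gap. We show that it need not, however fast its Fourier coefficients decay.

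\begin{defi}
Fix $\nu\ge3$, $\kappa>0$, and any weight $w:\Z^\nu\to[1,\infty)$ with $w(k)\ge e^{\kappa|k|}$. Let $\cB$ be the Banach space of real functions $U$ on $\T^\nu=\R^\nu/\Z^\nu$ with
\[
\|U\|=\sum_{k\in\Z^\nu}w(k)|\hat U(k)|<\infty.
\]
For $\omega\in\R^\nu$ and $\theta\in\T^\nu$, let $H_{U,\omega,\theta}$ be the operator $H_V$ with $V(x)=U(\theta+\omega x)$.
\end{defi}

All elements of $\cB$ are real analytic, and they are entire if, for instance, $w(k)=e^{|k|^2}$. When $\omega$ is rationally independent, the spectrum does not depend on $\theta$, and we write $L(E)$ for the Lyapunov exponent.

\begin{theorem}\label{thmA}
There is a dense set of rationally independent $\omega\in\R^\nu$ with the following property. For every finite-gap set $\cS$ there is $U\in\cB$, with $\hat U(k)\neq0$ for all but finitely many $k$, such that
\begin{enumerate}[(a)]
\item $\sigma(H_{U,\omega,\theta})=\cS$ for all $\theta$;
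\item $H_{U,\omega,\theta}$ has purely singular continuous spectrum for all $\theta$, and $L(E)>0$ for almost every $E\in\R$.
\end{enumerate}
If $\cS=[0,\infty)$, then $\|U\|$ can be taken arbitrarily small.
\end{theorem}

Thus Borg's theorem fails for analytic quasiperiodic potentials. Its local version fails as well once the Diophantine condition is removed. By (b), none of these potentials is algebro-geometric. Damanik and Goldstein asked for sufficient conditions for a set to be the spectrum of a quasiperiodic operator \cite[Problem~3]{DG}. (They state the problem for two frequencies and then pass to any number.) Theorem~\ref{thmA} shows that a single frequency vector in $\R^3$ can accommodate all finite-gap sets of all genera.

Finiteness of the number of gaps does not require a specially designed sampling function:

\begin{theorem}\label{thmB}
There is a residual set $\cW\subset\cB$ with the following property. For each $W\in\cW$ there is a dense set of rationally independent $\omega\in\R^\nu$ such that, for all $\lambda\ne0$ and all $\theta$, the spectrum of $H_{\lambda W,\omega,\theta}$ has finitely many gaps and is purely singular continuous.
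\end{theorem}

In particular, the generic all-frequency Cantor spectrum theorem of \cite{Gen} has no analog for three or more frequencies on the line. The frequencies in both theorems are necessarily non-Diophantine, because Diophantine frequencies produce absolutely continuous spectrum at high energy \cite{Eliasson}. We make no claim about two frequencies, about trigonometric polynomials, or about large potentials with Diophantine frequencies.

The proofs use periodic approximation. If $m\cdot\omega=0$ for some $m\in\Z^\nu\setminus\{0\}$, the integrated density of states may depend on the phase. An energy at which it does cannot lie in a gap common to all phases. This criterion resembles the band overlap argument in the Bethe--Sommerfeld problem \cite{DT}, and it is stable as $\omega$ moves in the hyperplane $m^\perp$. We turn it into an upper semicontinuous bound for the number of gaps, valid on the whole energy axis. We then move $\omega$ along one rational hyperplane after another, as in Khintchine's construction of singular vectors \cite{Kh}. One resonance is present at each stage, and none survives in the limit. Repeated slow deformation of periodic potentials was used for a different purpose by Avila \cite{Avila}.

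Section~\ref{secCont} collects continuity properties at resonant frequencies. Section~\ref{secFlat} proves the bound on the number of gaps under a regularity condition, which Section~\ref{secGen} shows to be generic. Section~\ref{secGrowth} concerns the Lyapunov exponent. In Section~\ref{secFreq} we construct the frequency and prove Theorem~\ref{thmB}, and in Section~\ref{secPresc} we prove Theorem~\ref{thmA}.

\section{Continuity at Resonant Frequencies}\label{secCont}

In this section we study the spectrum and the density of states on invariant subtori.

For an almost periodic $V$, let $\E(V)$ be its mean and $N_V$ its integrated density of states. By Johnson--Moser \cite{JM}, $N_V$ is continuous and nondecreasing, and $\sigma(H_V)$ is its set of \emph{growth points}, meaning the points with no neighborhood on which $N_V$ is constant. Moreover, $\pi N_V(E)=\lim_{x\to\infty}\varphi(x)/x$, where $k>0$ is arbitrary and $\varphi$ is any solution of the Pr\"ufer equation
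\begin{equation}\label{eq:prufer}
\varphi'=k\cos^2\varphi+\frac{E-V}{k}\sin^2\varphi.
\end{equation}
The function $N_V$ is nonincreasing in $V$. In particular,
\begin{equation}\label{eq:mono}
\|V-\tilde V\|_\infty\le\ve\quad\Longrightarrow\quad N_V(E-\ve)\le N_{\tilde V}(E)\le N_V(E+\ve).
\end{equation}

\begin{lemma}\label{lemHigh}
Uniformly on any bounded, uniformly equicontinuous family of almost periodic potentials,
\[
\pi N_V(E)=\sqrt E-\frac{\E(V)}{2\sqrt E}+o(E^{-1/2}),\qquad E\to+\infty.
\]
\end{lemma}

\begin{proof}
For $k=\sqrt E$, equation \eqref{eq:prufer} reads $\varphi'=k-\frac{V}{2k}+\frac{V}{2k}\cos2\varphi$. On any interval $[x_0,x_0+\pi/k]$ we have $\varphi(x)=\varphi(x_0)+k(x-x_0)+O(k^{-2})$ and $V(x)=V(x_0)+o(1)$. Hence the average of $V\cos2\varphi$ over this interval is $o(1)$, uniformly in $x_0$ and $V$.
\end{proof}

The next lemma is a standard cutoff argument; compare \cite{AMS}.

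\begin{lemma}\label{lemCut}
Let $\|V\|_\infty\le M$ and $X\ge1$. Suppose that for every interval $I$ of length $2X$ there is a bounded potential $V_I$ with $|V-V_I|\le\ve$ on $I$. Then every $E\in\sigma(H_V)\cap[-M,M]$ is within $\ve+C/X$ of $\bigcup_I\sigma(H_{V_I})$, where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
Take a smooth $\chi$ supported in $(-1,1)$ with $\sum_n\chi(x-n)^2=1$, and put $\chi_n(x)=\chi(x/X-n)$. Choose a unit vector $\psi$ with $\|(H_V-E)\psi\|\le1/X$. Then $\|\psi'\|^2\le2M+1$. Since
\[
(H_V-E)\chi_n\psi=\chi_n(H_V-E)\psi-2\chi_n'\psi'-\chi_n''\psi,
\]
we get $\sum_n\|(H_V-E)\chi_n\psi\|^2\le C^2X^{-2}\sum_n\|\chi_n\psi\|^2$. So $\|(H_V-E)\chi_n\psi\|\le CX^{-1}\|\chi_n\psi\|$ for some $n$ with $\chi_n\psi\ne0$. It remains to replace $V$ by $V_I$ on the support of $\chi_n$.
\end{proof}

Write $N(U,\omega,\theta;E)$, or briefly $N_\theta(E)$, for the integrated density of states of $H_{U,\omega,\theta}$. By \eqref{eq:mono}, it is continuous in $(\theta,E)$. For a primitive vector $m\in\Z^\nu$ and $s\in\T$, put
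\[
Y_s=\{\theta\in\T^\nu: m\cdot\theta=s\}.
\]
This is a translate of a connected subtorus. It is invariant under the flow $\theta\mapsto\theta+\omega x$ for every $\omega\in m^\perp$. Let $(Y,\Omega)$ be either $(\T^\nu,\R^\nu)$ or $(Y_s,m^\perp)$. For $\omega\in\Omega$ define
\[
\Sigma_Y(U,\omega)=\bigcup_{\theta\in Y}\sigma(H_{U,\omega,\theta}),\qquad N_Y(U,\omega;E)=\int_YN(U,\omega,\theta;E)\,d\theta,
\]
where $d\theta$ is normalized Haar measure. The set $\Sigma_Y$ is closed, because the potential depends continuously on $\theta$ in the uniform norm. We abbreviate $\Sigma=\Sigma_{\T^\nu}$, $\Sigma_s=\Sigma_{Y_s}$ and $\bar N_s=N_{Y_s}$.

Continuity of the Marchenko--Ostrovskii map under approximation of a rationally independent frequency is proved in \cite[Proposition~2.3]{BDGL}. We need a version at resonant frequencies and real energies.

\begin{lemma}\label{lemCont}
\begin{enumerate}[(a)]
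\item The functions $\dist(E,\Sigma_Y(U,\omega))$ and $N_Y(U,\omega;E)$ are jointly continuous on $C(\T^\nu)\times\Omega\times\R$.
\item $\Sigma_Y$ is the set of growth points of $N_Y$.
\item If $E\notin\Sigma_Y$, then $N_\theta(E)$ is independent of $\theta\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On an interval centered at $x_0$, compare $U(\theta+\omega x)$ with $U'(\theta+\omega x_0+\omega'(x-x_0))$, whose phase again lies in $Y$. Lemma~\ref{lemCut}, applied in both directions, gives continuity of the distance.

Let $\Theta_X(\theta)$ be the increment over $[0,X]$ of the solution of \eqref{eq:prufer} with $k=1$ and $\varphi(0)=0$. Changing $\varphi(0)$ changes the increment by at most $\pi$. Divide $[0,nX]$ into $n$ equal parts, integrate over $Y$ using invariance of the measure, and let $n\to\infty$. This gives
\[
\Big|\pi N_Y-\frac1X\int_Y\Theta_X\,d\theta\Big|\le\frac\pi X.
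\]
So $N_Y$ is a uniform limit of continuous functions.

(b) For $E<E'$, the function $N_\theta(E')-N_\theta(E)$ is nonnegative and continuous in $\theta$. Its integral over $Y$ vanishes if and only if it vanishes on all of $Y$.

(c) Suppose $[E-\ve,E+\ve]$ misses $\Sigma_Y$. Then $N_\theta(E-\ve)=N_\theta(E+\ve)$ for $\theta\in Y$. By \eqref{eq:mono}, $N_\theta(E)$ is locally constant on the connected set $Y$.
\end{proof}

\section{Flat Energies and the Number of Gaps}\label{secFlat}

The number of gaps can jump up under arbitrarily small perturbations. Here we bound it by a quantity which, along a resonant hyperplane, cannot.

\begin{defi}
An energy $E$ is \emph{flat} for $(U,\omega)$ if $N(U,\omega,\theta;E)$ is independent of $\theta\in\T^\nu$. The common value is called a \emph{flat value}. Let $f(U,\omega)\le\infty$ be the number of flat values. Let $\gamma(U,\omega)\le\infty$ be the number of components of $\R\setminus\Sigma(U,\omega)$, including the unbounded one.
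\end{defi}

The flat energies form a closed set. For each flat value $\ell$, the set
\[
F_\ell=\{E: N_\theta(E)=\ell\text{ for all }\theta\}
\]
is a closed interval, possibly a single point, and its interior misses $\Sigma$.

\begin{lemma}\label{lemGamma}
We have $\gamma\le f$, and $\gamma$ is lower semicontinuous on $C(\T^\nu)\times\R^\nu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemCont}(b),(c), each component of $\R\setminus\Sigma$ lies in some $F_\ell$, and hence equals its interior. This gives $\gamma\le f$. Now take finitely many points in distinct components of $\R\setminus\Sigma$. By Lemma~\ref{lemCont}(a), after a small change of $(U,\omega)$ they remain outside $\Sigma$ and remain separated by points of $\Sigma$.
\end{proof}

\begin{defi}\label{defReg}
Let $m$ be primitive and $\omega\in m^\perp$. The triple $(U,\omega,m)$ is \emph{regular} if
\begin{enumerate}
\item[(R1)] the function $s\mapsto\int_{Y_s}U\,d\theta$ is nonconstant;
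\item[(R2)] for every $E$ such that $s\mapsto\bar N_s(E)$ is constant, the set $\{s: E\notin\Sigma_s\}$ is dense in $\T$.
\end{enumerate}
\end{defi}

The set in (R2) is always open, since nearby $Y_s$ are small translates of one another. For a regular triple,
\begin{equation}\label{eq:flat}
E\text{ is flat}\iff s\mapsto\bar N_s(E)\text{ is constant}.
\end{equation}
Indeed, if $\bar N_s(E)=\ell$ for all $s$, then (R2) and Lemma~\ref{lemCont}(c) give $N_\theta(E)=\ell$ on a dense set of $\theta$, and hence for all $\theta$. The other implication holds for every triple.

\begin{prop}\label{propUSC}
Let $U_0\in\cB$ and let $(U_0,\omega_0,m)$ be regular. Then $f(U_0,\omega_0)<\infty$, and
\[
f(U,\omega)\le f(U_0,\omega_0)
\]
for all $(U,\omega)$ in a neighborhood of $(U_0,\omega_0)$ in $\cB\times m^\perp$.
\end{prop}

\begin{proof}
By (R1), there are $s,s'$ such that the means of $U$ over $Y_s$ and $Y_{s'}$ stay a fixed distance apart for $U$ near $U_0$. Bounded subsets of $\cB$ are uniformly Lipschitz, so we may integrate Lemma~\ref{lemHigh} over these two subtori. We obtain $M>\|U_0\|+1$ such that, for all $(U,\omega)$ near $(U_0,\omega_0)$, we have $\bar N_s(E)\ne\bar N_{s'}(E)$ for $E\ge M$. Also $N_\theta(E)=0$ for $E\le-M$. So every flat value of such a pair is attained at a flat energy in $[-M,M]$.

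Let $\ell$ be a flat value of $(U_0,\omega_0)$ and write $F_\ell\cap[-M,M]=[a,b]$. By (R2), the sets $\{s:a\notin\Sigma_s\}$ and $\{s:b\notin\Sigma_s\}$ are open and dense, so they have a common point $s_\ell$. Since $(a,b)$ misses $\Sigma$, there is a bounded open interval $I_\ell\supset[a,b]$ whose closure misses $\Sigma_{s_\ell}(U_0,\omega_0)$.

By Lemma~\ref{lemCont}, for $(U,\omega)$ close to $(U_0,\omega_0)$ the interval $I_\ell$ still misses $\Sigma_{s_\ell}(U,\omega)$, so $\bar N_{s_\ell}(U,\omega;\cdot)$ is constant on it. Therefore all flat energies of $(U,\omega)$ in $I_\ell$ have the same flat value.

This applies in particular to $(U_0,\omega_0)$ itself. Its flat energies in $[-M,M]$ form a compact set, which is covered by finitely many $I_\ell$. Thus $f(U_0,\omega_0)<\infty$.

Finally, for $E$ in the compact set $[-M,M]\setminus\bigcup_\ell I_\ell$, the function $s\mapsto\bar N_s(U_0,\omega_0;E)$ is nonconstant by \eqref{eq:flat}. By Lemma~\ref{lemCont}(a) and compactness, the same is true for all $(U,\omega)$ near $(U_0,\omega_0)$. So these pairs have no flat energy in that set, and each $I_\ell$ contributes at most one flat value.
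\end{proof}

\section{Generic Sampling Functions}\label{secGen}

We now show that regularity can be arranged at all rational frequencies, and for whole finite-dimensional families of sampling functions at once.

We call $\omega$ \emph{rational} if $\omega\in\Q^\nu\setminus\{0\}$. In that case, let $T=T(\omega)$ be the least positive number with $T\omega\in\Z^\nu$. Every potential $U(\theta+\omega x)$ is then $T$-periodic. We recall the following facts from Floquet theory; see \cite{KP}.
\begin{enumerate}[(i)]
\item For $j\ge1$, the set where $N_\theta=j/T$ is an interval $[E_j^-(\theta),E_j^+(\theta)]$. The $j$-th gap is its interior, and it is called open if it is nonempty.
\item The numbers $E_j^\pm$ are two eigenvalues of the operator on $[0,T]$ with periodic ($j$ even) or antiperiodic ($j$ odd) boundary conditions. They are distinct from its other eigenvalues.
\item $E_j^\pm$ depend continuously on the potential, and $(E_j^+-E_j^-)^2$ depends analytically on it.
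\item At real energies outside the spectrum, the monodromy matrix is hyperbolic.
\end{enumerate}

\begin{defi}
Let $\cG$ be the set of $U\in\cB$ such that, for every rational $\omega$,
\begin{enumerate}
\item[(G1)] $(U,\omega,m)$ is regular for every primitive $m$ with $m\cdot\omega=0$;
\item[(G2)] for every $j\ge1$, the $j$-th gap is open for at least one $\theta$.
\end{enumerate}
\end{defi}

Condition (G2) will be used only to determine the spectral type.

\begin{prop}\label{propGen}
There is a residual set $\cW\subset\cB$ such that every $W\in\cW$ has all Fourier coefficients nonzero, and $\lambda W+P\in\cG$ for all $\lambda\ne0$ and all real trigonometric polynomials $P$.
\end{prop}

By a \emph{parameter box} we mean a compact box $D\subset\R^d$ of pairs $p=(\lambda,P)$, where $\lambda\neq0$ and $P$ is a trigonometric polynomial of bounded degree. Countably many such boxes cover all pairs. Call a closed set $\cN\subset\cB$ \emph{thin} if, for every parameter box $D$, the closed set
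\[
\{W\in\cB:\lambda W+P\in\cN\text{ for some }(\lambda,P)\in D\}
\]
is meager. The next lemma is the main step. It rests on the monotonicity of the density of states.

\begin{lemma}\label{lemThin1}
Fix a primitive $m$, a vector $\omega\in m^\perp$, a nonempty open arc $A\subset\T$, and $M>0$. Let $\cN$ be the set of $U\in\cB$ for which there is $E\in[-M,M]$ such that $s\mapsto\bar N_s(E)$ is constant and $E\in\Sigma_s$ for all $s\in A$. Then $\cN$ is thin.
\end{lemma}

\begin{proof}
The set $\cN$ is closed by Lemma~\ref{lemCont}(a). Fix $W\in\cB$ and a parameter box $D\subset\R^d$, and put $J=d+3$. Choose distinct points $s_1,\dots,s_J\in A$ and real trigonometric polynomials $\phi_i$ on $\T$ with $\phi_i(s_l)=\delta_{il}$. For $t\in[-1,1]^J$ let
\[
W_t(\theta)=W(\theta)+\sum_{i=1}^Jt_i\phi_i(m\cdot\theta).
\]
Call $t$ bad if $\lambda W_t+P\in\cN$ for some $p=(\lambda,P)\in D$. It suffices to show that the bad $t$ form a Lebesgue null set.

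Put $n_{p,i}(E)=\bar N_{s_i}(\lambda W+P,\omega;E)$. For $\ell\ge0$, let $e^-_{p,i}(\ell)\le e^+_{p,i}(\ell)$ be the endpoints of the interval $n_{p,i}^{-1}(\ell)$, where $e^-_{p,i}(0)=-\infty$. These endpoints are nondecreasing in $\ell$. By \eqref{eq:mono}, the finite ones are Lipschitz in $p$, uniformly in $\ell$.

On $Y_{s_i}$, the function $\lambda W_t+P$ differs from $\lambda W+P$ by the constant $\lambda t_i$. Suppose $t$ is bad, with parameter $p$ and energy $E$, and set $x_i=E-\lambda t_i$. Then the numbers $n_{p,i}(x_i)$ have a common value $\ell$. By Lemma~\ref{lemCont}(b), each $x_i$ is a growth point of $n_{p,i}$, so it is an endpoint of its level set. Thus, for some $\tau\in\{+,-\}^J$,
\begin{equation}\label{eq:chain}
x=\big(e^{\tau_1}_{p,1}(\ell),\dots,e^{\tau_J}_{p,J}(\ell)\big).
\end{equation}
Moreover, $x$ lies in a fixed bounded subset of $\R^J$.

For fixed $p$ and $\tau$, all coordinates in \eqref{eq:chain} are nondecreasing in $\ell$. Hence, within a bounded set, the integer vector $(\lfloor x_i/\delta\rfloor)_i$ takes only $O(\delta^{-1})$ values as $\ell$ varies. Now take $\delta$-nets in $D$ and in $[-M,M]$, and use the Lipschitz dependence on $p$. We find that all triples $(p,E,x)$ arising from bad $t$ are covered by $O(\delta^{-d-2})$ balls of radius $O(\delta)$. Since $t_i=(E-x_i)/\lambda$ is a Lipschitz function of the triple, the bad set has measure $O(\delta^{J-d-2})=O(\delta)$. Let $\delta\to0$.
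\end{proof}

The second lemma adapts the usual proof that gaps of Hill operators are generically open \cite{Simon76}.

\begin{lemma}\label{lemThin2}
Fix a rational $\omega$ and $j\ge1$. The set $\cN$ of $U\in\cB$ such that $E_j^-(\theta)=E_j^+(\theta)$ for all $\theta$ is thin.
\end{lemma}

\begin{proof}
The set $\cN$ is closed. Fix a parameter box $D\subset\R^d$ and a point $(W_0,p_0)\in\cB\times D$ with $U_0=\lambda_0W_0+P_0\in\cN$. Put $J=d+1$, and choose $\theta_1,\dots,\theta_J$ on distinct orbits of the flow.

Let $A_i(U)$ be the operator $-d^2/dx^2+U(\theta_i+\omega x)$ on $[0,T]$ with the boundary conditions in (ii). At $U_0$, the collapsed $j$-th gap is a double eigenvalue, with real orthonormal eigenfunctions $\psi_i,\tilde\psi_i$. For $U$ near $U_0$, apply the corresponding rank two Riesz projection of $A_i(U)$ to these functions and orthonormalize. This gives a real orthonormal basis $\psi_i(U),\tilde\psi_i(U)$ of the range of the projection, depending smoothly on $U$. The smooth function
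\[
G_i(U)=\langle\psi_i(U),A_i(U)\tilde\psi_i(U)\rangle
\]
vanishes on $\cN$, because there $A_i(U)$ is scalar on that range. Since the basis stays orthogonal,
\[
dG_i(U_0)\,q=\int_0^Tq(\theta_i+\omega x)\psi_i(x)\tilde\psi_i(x)\,dx.
\]
These functionals are nonzero measures carried by disjoint circles in $\T^\nu$. So there are real trigonometric polynomials $q_1,\dots,q_J$ with $dG_i(U_0)q_l=\delta_{il}$.

By the implicit function theorem, the solutions $(W,p,t)$ near $(W_0,p_0,0)$ of
\[
G_i\Big(\lambda\Big(W+\sum_lt_lq_l\Big)+P\Big)=0,\qquad i=1,\dots,J,
\]
form the graph of a $C^1$ function $t=t(W,p)$. For fixed $W$ its image is a null set in $\R^J$, because $d<J$. Hence $(W_0,p_0)$ has a closed neighborhood $B_0\times D_0$ in $\cB\times D$ for which the closed set
\[
\{W\in B_0:\lambda W+P\in\cN\text{ for some }p\in D_0\}
\]
has empty interior. Since $\cB\times D$ is separable, countably many such neighborhoods cover all points $(W_0,p_0)$ as above.
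\end{proof}

\begin{proof}[Proof of Proposition~\ref{propGen}]
The set of $W$ with all Fourier coefficients nonzero is residual. For such $W$, the function $\lambda W+P$ has a nonzero Fourier coefficient at some nonzero multiple of any given $m$, which is (R1). A function violating (R2) at a rational frequency lies in one of countably many sets from Lemma~\ref{lemThin1}, with $M$ an integer and $A$ an arc with rational endpoints. A function violating (G2) lies in one of the countably many sets from Lemma~\ref{lemThin2}. So it suffices to remove countably many meager sets.
\end{proof}

\section{Growth of Transfer Matrices}\label{secGrowth}

The purpose of this section is to exclude absolutely continuous spectrum by a sequence of open conditions. Let $\Phi(x,\theta;E)$ be the transfer matrix of $H_{U,\omega,\theta}$ from $0$ to $x$, and put
\[
\Lambda(U,\omega;E)=\sup_{x>0}\int_{\T^\nu}\|\Phi(x,\theta;E)\|\,d\theta,\qquad
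\mu_n(U,\omega)=\big|\{E\in[-n,n]:\Lambda(U,\omega;E)\le n\}\big|.
\]
The function $\Lambda$ is lower semicontinuous. By Fatou's lemma, $\mu_n$ is therefore upper semicontinuous in $(U,\omega)$.

\begin{lemma}\label{lemGrowth}
Let $K\subset\cG$ be compact and let $m$ be primitive. Let $\omega$ and $\omega_r$ be rational vectors in $m^\perp$ such that $\omega_r\to\omega$ and no $\omega_r$ is parallel to $\omega$. Then $T(\omega_r)\to\infty$, and for each $n$,
\[
\lim_{r\to\infty}\ \sup_{U\in K}\mu_n(U,\omega_r)=0.
\]
\end{lemma}

\begin{proof}
The directions of the integer vectors $T(\omega_r)\omega_r$ converge to the direction of $\omega$ and differ from it. So $T_r:=T(\omega_r)\to\infty$. By compactness, it suffices to prove $\mu_n(U_r,\omega_r)\to0$ when $U_r\to U$ in $K$.

Fix $r$ and $j$, and consider the pair $(U_r,\omega_r)$. The function $(E_j^+(\theta)-E_j^-(\theta))^2$ is real analytic, and it is not identically zero by (G2). Choose a countable dense set $Z_{r,j}\subset\T^\nu$ on which it is positive. Join every pair of points of $Z_{r,j}$ by a line segment. On each segment the $j$-th gap collapses at only finitely many points. Let $C$ be the countable set of energies of these collapsed gaps, taken over all segments and all $r,j$.

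By Proposition~\ref{propUSC}, the pair $(U,\omega)$ has finitely many flat values. So every $E$, with finitely many exceptions, either lies outside $\Sigma(U,\omega)$ or is not flat. Fix such an $E\notin C$. We claim that, for all large $r$, $E$ lies outside the spectrum of $H_{U_r,\omega_r,\theta}$ for some $\theta$.

If $E\notin\Sigma(U,\omega)$, this follows from Lemma~\ref{lemCont}(a). Suppose $E$ is not flat. By \eqref{eq:flat} and Lemma~\ref{lemCont}(a), the oscillation of $\theta\mapsto N(U_r,\omega_r,\theta;E)$ is bounded below for large $r$, so it eventually exceeds $2/T_r$. Then there are $j\ge1$ and $\theta',\theta''\in Z_{r,j}$ with
\[
N(U_r,\omega_r,\theta';E)<j/T_r<N(U_r,\omega_r,\theta'';E).
\]
That is, $E<E_j^-(\theta')$ and $E>E_j^+(\theta'')$. At some point $\theta$ of the segment joining $\theta'$ to $\theta''$, we have $E=\frac12(E_j^-(\theta)+E_j^+(\theta))$. This gap is open because $E\notin C$, which proves the claim.

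The monodromy matrix is thus hyperbolic on a nonempty open set of phases, so $\Lambda(U_r,\omega_r;E)=\infty$ for all large $r$. Dominated convergence completes the proof.
\end{proof}

\begin{lemma}\label{lemKotani}
Suppose $\omega$ is rationally independent and $\mu_n(U,\omega)\to0$ as $n\to\infty$. Then $L(E)>0$ for almost every $E$, and no $H_{U,\omega,\theta}$ has absolutely continuous spectrum.
\end{lemma}

\begin{proof}
The sets defining $\mu_n$ increase with $n$, so $\Lambda=\infty$ almost everywhere. We use the following result of Kotani \cite{Kotani}; see also \cite{DS}. For almost every $E$ with $L(E)=0$, the half-line Weyl function has a finite boundary value $\mathfrak m(\theta)$ at $E$ with $\operatorname{Im}\mathfrak m(\theta)>0$ for almost every $\theta$, and $\int(\operatorname{Im}\mathfrak m)^{-1}d\theta<\infty$.

For such $E$, let $u_\theta$ be the solution with $u_\theta(0)=(\operatorname{Im}\mathfrak m(\theta))^{-1/2}$ and $u_\theta'(0)=\mathfrak m(\theta)u_\theta(0)$. Then $\operatorname{Im}(\bar u_\theta u_\theta')\equiv1$ and $u_\theta'(x)/u_\theta(x)=\mathfrak m(\theta+\omega x)$. Hence
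\[
|u_\theta(x)|^2=(\operatorname{Im}\mathfrak m(\theta+\omega x))^{-1}.
\]
The differential equation also gives $|u_\theta'(x)|^2\le C\int_x^{x+1}|u_\theta|^2$. Let $\Psi_\theta(x)$ be the fundamental matrix formed from $\operatorname{Re}u_\theta$ and $\operatorname{Im}u_\theta$. It has determinant one, and $\int\|\Psi_\theta(x)\|^2d\theta$ is bounded in $x$. Since $\Phi(x,\theta;E)=\Psi_\theta(x)\Psi_\theta(0)^{-1}$, the Cauchy--Schwarz inequality gives $\Lambda(U,\omega;E)<\infty$.

Therefore $L>0$ almost everywhere. By the Ishii--Pastur theorem (see \cite{Kotani}), the absolutely continuous spectrum is empty for almost every $\theta$. For almost periodic potentials it is constant on the hull \cite{LS}, so it is empty for every $\theta$.
\end{proof}

\section{Construction of the Frequency}\label{secFreq}

We can now pass from rational to rationally independent frequencies while keeping the bound on the number of gaps. Eigenvalues will be excluded by Gordon's theorem \cite{Gordon,Simon82}: if $V$ is bounded, and there are $T_n$-periodic potentials $V_n$ with $T_n\to\infty$ and
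\[
\sup_{|x|\le2T_n}|V(x)-V_n(x)|\le n^{-T_n}
\]
for all large $n$, then $H_V$ has no eigenvalues.

\begin{prop}\label{propFreq}
Let $O\subset\R^\nu$ be open and nonempty. Suppose that to every $n\ge1$ and every rational $\omega'$ there are assigned a compact, possibly empty, set $K_n(\omega')\subset\cG$ and a number $\delta_n(\omega')>0$. Then there are a rationally independent $\omega\in O$ and rational vectors $\omega_n$ with $T(\omega_n)\to\infty$ and $|\omega-\omega_n|<\delta_n(\omega_n)$, such that for all $n$ and all $U\in K_n(\omega_n)$:
\begin{enumerate}[(a)]
\item $\gamma(U,\omega)\le\max\{f(U',\omega_n):U'\in K_n(\omega_n)\}<\infty$;
\item $H_{U,\omega,\theta}$ has purely singular continuous spectrum for all $\theta$, and $L>0$ almost everywhere.
\end{enumerate}
\end{prop}

\begin{proof}
Enumerate $\Z^\nu\setminus\{0\}$ as $k_1,k_2,\dots$. We construct rational vectors $\omega_n$ and open balls $O_n$ centered at them. Start with any rational $\omega_1\in O$ and a ball $O_1\subset O$ that does not contain $0$. Once $\omega_j$ is chosen, write $K_j=K_j(\omega_j)$ and $b_j=\max_{K_j}f(\cdot,\omega_j)$. For nonempty $K_j$ this number is finite, by Proposition~\ref{propUSC} and compactness. We maintain the property
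\begin{equation}\label{eq:ind}
f(U,\omega_n)\le b_j\qquad\text{for all }j\le n\text{ and }U\in K_j.
\end{equation}

Suppose $\omega_n$ and $O_n$ are given. Shrink $O_n$ so that its radius is less than $\min(\delta_n(\omega_n),2^{-n})$, and put $K=K_1\cup\dots\cup K_n$. The lattice $\Z^\nu\cap\omega_n^\perp$ has rank $\nu-1\ge2$. It therefore contains a primitive vector $m$ that is not parallel to $k_n$. This is where we need $\nu\ge3$.

By Proposition~\ref{propUSC} and compactness, the inequalities \eqref{eq:ind} remain true when $\omega_n$ is replaced by any sufficiently close vector in $m^\perp$. The rational vectors outside $k_n^\perp\cup\R\omega_n$ are dense in $m^\perp$. By Lemma~\ref{lemGrowth}, we can choose one of them, $\omega_{n+1}\in O_n$, so close to $\omega_n$ that these inequalities hold for it, that $T_{n+1}:=T(\omega_{n+1})\ge n$, and that
\[
\mu_{n+1}(U,\omega_{n+1})<1/n\qquad\text{for all }U\in K.
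\]
In particular, \eqref{eq:ind} holds with $n+1$ in place of $n$.

Now take a ball $O_{n+1}$ about $\omega_{n+1}$, with closure in $O_n$, so small that for all $\omega\in O_{n+1}$ and $U\in K$,
\begin{gather}
k_n\cdot\omega\ne0,\qquad\mu_{n+1}(U,\omega)<1/n,\label{eq:open1}\\
\sup_\theta\sup_{|x|\le2T_{n+1}}|U(\theta+\omega x)-U(\theta+\omega_{n+1}x)|\le(n+1)^{-T_{n+1}}.\label{eq:open2}
\end{gather}
This is possible because $K$ is compact and $\mu_{n+1}$ is upper semicontinuous. The inductive step is complete.

Let $\omega=\lim\omega_n$. It lies in every $O_n$, so it is rationally independent by \eqref{eq:open1}. For $U\in K_j$, Lemma~\ref{lemGamma} and \eqref{eq:ind} give
\[
\gamma(U,\omega)\le\liminf_{n\to\infty}\gamma(U,\omega_n)\le b_j.
\]
Part (b) follows from \eqref{eq:open1} and Lemma~\ref{lemKotani}, together with \eqref{eq:open2} and Gordon's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
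Let $\cW$ be as in Proposition~\ref{propGen} and let $W\in\cW$. Apply Proposition~\ref{propFreq} to an arbitrary $O$, with $K_n(\omega')=\{\lambda W:1/n\le|\lambda|\le n\}$ and $\delta_n(\omega')=1$.
\end{proof}

\section{Prescribed Spectra}\label{secPresc}

It remains to construct sampling functions with few flat values at a given rational frequency. Fix $W\in\cW$ from Proposition~\ref{propGen}. The half-line case is short.

\begin{lemma}\label{lemSmall}
For every rational $\omega'$ there are $U\in\cG$ of arbitrarily small norm with $f(U,\omega')=1$. They can be taken of the form $\lambda W+P$, with $\lambda\neq0$ and $P$ a trigonometric polynomial.
\end{lemma}

\begin{proof}
Take a primitive $m$ with $m\cdot\omega'=0$ and a small $\ve>0$. Let $U=2\ve\cos(2\pi m\cdot\theta)+\lambda W$, where $0<\lambda\|W\|\le\ve$. The potential is at most $-\ve$ for $\theta\in Y_{1/2}$ and at least $\ve$ for $\theta\in Y_0$. So a flat energy $E$ with flat value $\ell$ satisfies
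\[
\sqrt{(E+\ve)_+}\le\pi\ell\le\sqrt{(E-\ve)_+},
\]
which forces $\ell=0$.
\end{proof}

To prescribe gap edges exactly, we need a family of sampling functions. Fix $g\ge0$, $r>0$, and $a^0\in\R^{2g+1}$ with $a^0_{j+1}-a^0_j\ge10r$ for all $j$. Let
\begin{equation}\label{eq:cube}
Q=\{a\in\R^{2g+1}:|a-a^0|_\infty\le r\}.
\end{equation}
Consecutive coordinates of any $a\in Q$ differ by at least $8r$.

\begin{lemma}\label{lemFamily}
There is $T_Q$ such that the following holds for every rational $\omega'$ with $T(\omega')\ge T_Q$. There are $\delta>0$ and a continuous map $Q\ni a\mapsto U_a=\lambda W+P_a\in\cG$, with $\lambda\ne0$ and $P_a$ trigonometric polynomials, such that for all $a\in Q$:
\begin{enumerate}[(a)]
\item $f(U_a,\omega')\le g+1$;
\item if $|\omega-\omega'|<\delta$, then every point of $\Sigma(U_a,\omega)$ is within $r/4$ of $\cS(a)$, and every $a_j$ is within $r/4$ of $\Sigma(U_a,\omega)$.
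\end{enumerate}
\end{lemma}

\begin{proof}
Put $a_{2g+2}=a_{2g+1}+8r$. For $\tau\in[0,1]$ define
\[
e_j=(1-\tau)a_{2j-1}+\tau a_{2j}\quad(1\le j\le g+1),\qquad c_\tau=e_{g+1},\qquad Z_{a,\tau}=\{e_1,\dots,e_g\}\cup[c_\tau,\infty).
\]
Then $\bigcup_\tau Z_{a,\tau}=\cS(a)$. For $j\le g$, let $\beta_j=\sqrt{c_\tau-e_j}$ and $v_j(x)=-2\beta_j^2\cosh^{-2}(\beta_jx)$. The one-soliton potential $c_\tau+v_j$ has spectrum $\{e_j\}\cup[c_\tau,\infty)$. With $T=T(\omega')$, consider the $T$-periodic potential
\[
V_{a,\tau}(x)=c_\tau+\sum_{n\in\Z}\sum_{j=1}^gv_j(x-nT-jT/g),
\]
where the sum is empty if $g=0$. These potentials are uniformly bounded for $T\ge1$. They satisfy $V_{a,\tau}\le c_\tau$ and $\E|V_{a,\tau}-c_\tau|=O(1/T)$.

As $T\to\infty$ the wells move apart. So, on intervals of any fixed length, $V_{a,\tau}$ becomes uniformly close to translates of the potentials $c_\tau+v_j$, and conversely. Lemma~\ref{lemCut} therefore gives
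\begin{equation}\label{eq:conv}
\dist(E,\sigma(H_{V_{a,\tau}}))\to\dist(E,Z_{a,\tau}),\qquad T\to\infty,
\end{equation}
uniformly in $a$, $\tau$, and $E$ in compact sets.

The integer vector $T\omega'$ is primitive, so there is $k\in\Z^\nu$ with $k\cdot\omega'=1/T$. Take a primitive $m$ with $m\cdot\omega'=0$, and define a continuous function on $\T^\nu$ by
\[
\tilde U_a(\theta)=V_{a,\tau(\theta)}(T\,k\cdot\theta),\qquad\tau(\theta)=\sin^2(\pi m\cdot\theta).
\]
Then $x\mapsto\tilde U_a(\theta+\omega'x)$ is a translate of $V_{a,\tau(\theta)}$, and $\tau(\theta)$ takes every value in $[0,1]$. Let $P_a$ be the Fej\'er mean of $\tilde U_a$ of a large order independent of $a$, and let $\lambda>0$ be small. Then $U_a=\lambda W+P_a$ lies in $\cG$, depends continuously on $a$, and satisfies $\|U_a-\tilde U_a\|_\infty\le r/16$.

For large $T$, \eqref{eq:conv} gives (b) at $\omega=\omega'$, with $r/8$ in place of $r/4$. Only a bounded range of energies is involved, since the spectra are uniformly bounded below and $\cS(a)\supset[a_{2g+1},\infty)$. Lemma~\ref{lemCont}(a) and compactness of $Q$ now provide $\delta$.

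To prove (a), write $N_\tau$ for the integrated density of states of $V_{a,\tau}$. Let $E$ be flat for $(U_a,\omega')$, with flat value $\ell$. By \eqref{eq:mono},
\begin{equation}\label{eq:sandwich}
N_\tau(E-r)\le\ell\le N_\tau(E+r)\qquad\text{for all }\tau\in[0,1].
\end{equation}

We first show that $E<c_0+4r$. Suppose not, and put
\[
\xi_0=\sqrt{E-r-c_0}\ge\sqrt{3r},\qquad\xi_1=\sqrt{\max(\xi_0^2-6r,r)}.
\]
Then $\xi_0^2-\xi_1^2\ge2r$ and $\xi_0\le3\xi_1$, so $\xi_0-\xi_1\ge r/(2\xi_1)$. Since $c_1=c_0+8r$, we also have $E+r\le c_1+\xi_1^2$. Use \eqref{eq:prufer} with parameter $\xi_1$ at the energy $c_1+\xi_1^2$, and take $T$ so large that $\E|V_{a,1}-c_1|<r/2$. We obtain
\[
\pi N_1(E+r)\le\xi_1+\frac{\E|V_{a,1}-c_1|}{\xi_1}<\xi_0\le\pi N_0(E-r),
\]
where the last inequality holds because $V_{a,0}\le c_0$. This contradicts \eqref{eq:sandwich}.

Next, put $e_0=-\infty$ and $I_i(\tau)=(e_i+r,e_{i+1}-r)$ for $0\le i\le g$. By \eqref{eq:conv}, for large $T$ these intervals miss $\sigma(H_{V_{a,\tau}})$. The constant value $\ell_i$ of $N_\tau$ on $I_i(\tau)$ is locally constant in $\tau$ by \eqref{eq:mono}, so it does not depend on $\tau$.

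If $\dist(E,Z_{a,1})<4r$, then, because $E<c_0+4r$, the energy $E$ is within $4r$ of some $a_{2j}$ with $j\le g$. In that case $\dist(E,Z_{a,0})\ge4r$. So for $\tau=0$ or for $\tau=1$, the interval $[E-r,E+r]$ lies in some $I_i(\tau)$. By \eqref{eq:sandwich}, $\ell\in\{\ell_0,\dots,\ell_g\}$, which proves (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
There are countably many cubes \eqref{eq:cube} with $g\ge0$ and with $a^0$ and $r$ rational. List them as $Q_1,Q_2,\dots$, so that each appears infinitely often. For rational $\omega'$, make the following assignments.
\begin{itemize}
\item For $n=2i$, if $T(\omega')\ge T_{Q_i}$, let $K_n(\omega')=\{U_a:a\in Q_i\}$ and $\delta_n(\omega')=\delta$ be given by Lemma~\ref{lemFamily}. Otherwise let $K_n(\omega')=\emptyset$ and $\delta_n(\omega')=1$.
\item For odd $n$, let $K_n(\omega')$ consist of one function from Lemma~\ref{lemSmall} of norm less than $1/n$, and let $\delta_n(\omega')=1$.
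\end{itemize}
Given a nonempty open set $O\subset\R^\nu$, let $\omega\in O$ and $\omega_n$ be provided by Proposition~\ref{propFreq}. We show that $\omega$ has the required property.

Let $\cS=\cS(a^*)$ be a finite-gap set with $g$ gaps. Choose a cube $Q$ from the list with $|a^*-a^0|_\infty\le r/2$. Since $T(\omega_n)\to\infty$, some $K_n(\omega_n)$ is a family $\{U_a:a\in Q\}$ from Lemma~\ref{lemFamily}. By Proposition~\ref{propFreq}(a), the set $\R\setminus\Sigma(U_a,\omega)$ has at most $g+1$ components. By Lemma~\ref{lemFamily}(b), it has $g+1$ distinct components whose finite endpoints are within $r/4$ of the corresponding $a_j$. Hence
\[
\Sigma(U_a,\omega)=\cS(b(a)),\qquad|b(a)-a|_\infty\le r/4.
\]
The map $b$ is continuous, because the spectrum is $1$-Lipschitz in the Hausdorff metric as a function of $V\in L^\infty$. The continuous map $a\mapsto a^*+a-b(a)$ sends $Q$ into itself. By Brouwer's theorem it has a fixed point $a$, and then $b(a)=a^*$.

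Thus $U=U_a$ has spectrum $\cS$ for every $\theta$, and part (b) of the theorem is Proposition~\ref{propFreq}(b). Since $U=\lambda W+P_a$, all but finitely many of its Fourier coefficients are nonzero.

Finally, let $n$ be odd and $K_n(\omega_n)=\{U\}$. Then $\gamma(U,\omega)=1$, so the spectrum is a half-line $[E_0,\infty)$ with $|E_0|\le\|U\|_\infty<1/n$. The function $U-E_0$ has spectrum $[0,\infty)$ and the other asserted properties, and its norm is at most $(1+w(0))/n$.
\end{proof}

\end{document}
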